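\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{Formation and Persistence of the FPU Knee\\ in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Fermi-Pasta-Ulam chain with $N$ particles and energy $\eps^2$ per particle is
started with random phases in its lowest $K\lesssim N\sqrt\eps$ modes. Its
spectrum is proved to decay faster than any power beyond a knee at mode number
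$N\sqrt\eps$, up to times $\eps^{-5/2+\delta}$. For $K/N\ge\eps^{3/2-2\delta}$, a
fixed fraction of the energy is proved to leave the initial band and to occupy
the scale of the knee. This takes a time of exact order $N/(\eps K)$, which is
$\eps^{-3/2}$ when $K\sim N\sqrt\eps$. All constants are independent of $N$, so
the results hold in the thermodynamic limit of the $\alpha+\beta$ model. For the
pure $\alpha$ model they hold for $N\le\exp(\eps^{-\eta})$.
\end{abstract}

\section{Introduction}

When Fermi, Pasta, and Ulam (FPU) placed the energy of a weakly anharmonic chain
in its longest waves, they found that it stayed among a few low modes
\cite{FPU}. For statistical mechanics, the question is whether anything of this
kind survives when the number $N$ of particles tends to infinity at a fixed
energy $\eps^2$ per particle.

Biello, Kramer, and Lvov \cite{BKL} addressed it for the $\alpha$ model with
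random initial phases. In their simulations the energy spreads up to a ``knee''
in the spectrum and then stalls. Weak turbulence theory gave them the location
of the knee and, for an initial band of comparable width, the time needed to
reach it:
\begin{equation}\label{laws}
 k_{\rm knee}\sim N\sqrt\eps,\qquad T_3\sim\eps^{-3/2}.
\end{equation}
They also observed that narrowing the initial band changes the time but not the
knee. These laws have much numerical and heuristic support
\cite{Shep,BGG,Pon,BLP}, and the onset of transfer has been related to shock
formation in an approximating Burgers equation \cite{GMPR,GGPRD}.

The rigorous results on such packets of modes require the energy per particle
to vanish as $N\to\infty$, or data which periodically repeat a short chain.
Bambusi and Ponno \cite{BP06} treated $\eps\sim N^{-2}$ up to times
$\eps^{-3/2}$ through the Korteweg--de Vries (KdV) equation. For
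$\eps\le cN^{-2}$, Bambusi and Maspero \cite{BM} proved exponential localization
up to times $\eps^{-2}$, which the survey \cite{BCM} records as the longest
proved lifetime. Recent KdV approximation theorems \cite{KL,HJ} concern data of
finite energy and times $\eps^{-3/2}|\log\eps|$. The adiabatic invariants of
\cite{MBC,GMMP} do survive the thermodynamic limit, but for data drawn from the
Gibbs measure, which are already in equipartition.

The closest work is that of Bambusi and Ponno \cite{BP26}. They combine the
integrals of the Toda lattice so that the quadratic part is a Sobolev seminorm.
This confines a packet when the \emph{total} energy $N\eps^2$ is small, for times
slightly below $(N\eps^2)^{-1}$. They leave the thermodynamic limit open, also
for a chain with a stabilizing quartic term.

We prove upper and lower bounds corresponding to both laws \eqref{laws},
uniformly in $N$. We also find how the transfer time depends on the initial
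band, and we extend the lifetime of the packet to $\eps^{-5/2+\delta}$. The model
is defined in Section~\ref{sec:model} and the results are stated in
Section~\ref{sec:results}.

The confinement is proved in Section~\ref{sec:knee}. Up to normalization, we use
the same Toda integrals as \cite{BP26}. Their nonnegativity is an instance of the
sum rules for Jacobi matrices \cite{KS,NPVY}. The main new step is to show that
they control the amplitude of the wave as well as its derivatives, although
their nonlinear terms are as large as their quadratic part. (Related
inequalities for orthogonal polynomials on the circle are studied by other
methods in \cite{Luk,Piao}.) Both sides of this estimate are sums over sites, so
it can be averaged along the chain.

The transfer of energy is proved in Section~\ref{sec:time}. If little energy lay
at the knee, the wave would obey the Burgers equation past the shock time
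without dissipation. We exclude this with a Lyapunov functional, suggested by
the fact that one entropy condition suffices for the Burgers equation \cite{DOW}.

\section{Fermi-Pasta-Ulam Model with Random Phases}\label{sec:model}

We write $y_j=(r_j,p_j)$ for the strains and momenta of a chain of period $N$:
\begin{equation}\label{fpu}
 \dot r_j=p_{j+1}-p_j,\qquad \dot p_j=V'(r_j)-V'(r_{j-1}).
\end{equation}
The sum of the site energies $e_j=p_j^2/2+V(r_j)$ is conserved. The Toda lattice
has the force
\[
 w(r)=\tfrac12(e^{2r}-1)=r+r^2+\tfrac23r^3+\cdots .
\]
We assume that $V$ is smooth, that $V(0)=0$, and that for some integer $m\ge3$
\begin{equation}\label{V}
 V(r)\ge c(r^2+r^4),\qquad |V''(r)|\le C(1+r^2),\qquad
 V'(r)-w(r)=O(r^m)\ \text{ as } r\to0 .
\end{equation}
The $\alpha+\beta$ model $V=r^2/2+r^3/3+\beta r^4/4$ satisfies \eqref{V} with
$m=3$ whenever $\beta>2/9$, and with $m=4$ if $\beta=2/3$. The pure $\alpha$
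model, $\beta=0$, is treated in Corollary~\ref{cor}. We keep the small parameter
in the data: our $r_j$ and $p_j$ are $\eps(q_j-q_{j+1})$ and $-\eps p_j$ in the
notation of \cite{BKL}.

Let $\theta_k=2\pi k/N$. Let $\xi_k,\xi_k'$ be independent copies of a complex
random variable $\xi$ with rotation invariant law, $\E|\xi|^2=1$, and
$\E e^{c|\xi|^2}<\infty$ for some $c>0$. Pure random phases and Gaussian
amplitudes are both allowed. The initial state consists of the two traveling
waves
\[
 u_0(x)=\frac1{\sqrt K}\sum_{k=1}^K\operatorname{Re}(\xi_ke^{i\theta_kx}),\qquad
 v_0(x)=\frac1{\sqrt K}\sum_{k=1}^K\operatorname{Re}(\xi'_ke^{i\theta_kx}),
\]
through
\begin{equation}\label{data}
 r_j(0)=\eps\,(u_0+v_0)(j+\tfrac12),\qquad p_j(0)=\eps\,(u_0-v_0)(j).
\end{equation}
Its law, and hence that of $y(t)$, is invariant under lattice shifts. We fix
an arbitrary $A>0$ and assume throughout that $K\ge1$ and
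\[
 \kappa:=2\pi K/N\le A\mu,\qquad\text{where }\mu:=\sqrt\eps .
\]
With $\hat r_k=N^{-1}\sum_jr_je^{-i\theta_kj}$, and likewise $\hat p_k$, the
ensemble averaged spectrum is
\[
 E_k(t)=\frac{\E\,(|\hat r_k|^2+|\hat p_k|^2)}{2\eps^2},\qquad -N/2<k\le N/2 .
\]
Initially $E_k=1/(2K)$ for $0<|k|\le K$, and $E_k=0$ otherwise. The effective
number of modes $n_{\rm eff}(t)$ is the exponential of the entropy of the
probability vector $E_k/\sum_lE_l$.

We write $S$ for the shift $(Sy)_j=y_{j+1}$, and put $\nabla=S-1$ and
$\Delta=S+S^{-1}-2$. We fix $\delta\in(0,1/2)$. Constants may depend on $V$, $m$,
$A$, $\delta$, the law of $\xi$, and the orders of the norms involved. They never
depend on $N$, $K$, $\eps$, or $t$. All statements hold for $\eps$ below a
constant of this kind.

\section{Stages of Relaxation from a Large-Scale Excitation}\label{sec:results}

The first result says that the energy does not pass the knee for a long time.

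\begin{theorem}\label{thm1}
Let $T_*=\eps^{-(m-1/2)+\delta}$. For all integers $k,n\ge0$, all
$1\le q<\infty$, and $0\le t\le T_*$,
\begin{equation}\label{moments}
 \big(\E|\nabla^ky_j(t)|^q\big)^{1/q}\le C_{k,q}\,\mu^{k+2},
\end{equation}
and
\begin{equation}\label{tail}
 \sum_l(\theta_l/\mu)^{2n}E_l(t)\le C_n,\qquad
 \sum_lE_l(t)=1+O(\eps),\qquad n_{\rm eff}(t)\le CN\sqrt\eps .
\end{equation}
In particular, the modes $|l|\ge MN\sqrt\eps$ hold at most a fraction
$C_nM^{-2n}$ of the energy.
\end{theorem}

For a generic chain $T_*=\eps^{-5/2+\delta}$, and for $\beta=2/3$ it is
$\eps^{-7/2+\delta}$. Even for a short chain, with $K=1$ and $\eps$ a fixed
multiple of $N^{-2}$, this raises the generic lifetime from $N^4$ \cite{BM} to
$N^{5-2\delta}$. The multiple need not be small, though our tail bound is
superpolynomial where that of \cite{BM} is exponential.

The second result describes the earlier stages. The energy first remains in the
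initial band, and then a fixed part of it occupies the scale of the knee,
even when the band is much narrower than the knee.

\begin{theorem}\label{thm2}
Suppose also that $\kappa\ge\eps^{3/2-2\delta}$, and put
\[
 \tau=\frac1{\eps\kappa}=\frac{N}{2\pi\eps K},\qquad \bar T=\eps^{-5/2+\delta},
\]
so that $\tau\le\eps^\delta\bar T$.
\begin{enumerate}
\item[(a)] For $0\le t\le\bar T$ we have $\sum_{|k|>K}E_k(t)\le C(\eps+t/\tau)$.
\item[(b)] There are $c_1,c_2,C_1>0$ such that, for $C_1\tau\le t\le\bar T$,
\[
 \frac1t\int_0^t\ \sum_{c_1\mu\le|\theta_k|\le\mu/c_1}E_k(t')\,dt'\ \ge\ c_2 .
\]
\item[(c)] Fix a sufficiently small constant $c_0>0$, and let $T_3$ be the first
time at which $\sum_{|k|>K}E_k=c_0$. Then $c\tau\le T_3\le C\tau$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm1} and part (b) locate the knee at order $N\sqrt\eps$,
independently of $K$. For $K\sim N\sqrt\eps$, part (c) is the law
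$T_3\sim\eps^{-3/2}$. In both theorems $N$ may tend to infinity with $\eps$ and
$K/N$ fixed.

The potential of the pure $\alpha$ model is unbounded below, so rare large
fluctuations must be excluded.

\begin{corollary}\label{cor}
Let $V=r^2/2+r^3/3$. There is $\eta>0$ such that, for $N\le\exp(\eps^{-\eta})$,
the solution exists up to time $\bar T$ on an event $\Omega$ of probability at
least $1-\exp(-\eps^{-\eta})$. Theorems~\ref{thm1} and~\ref{thm2} hold with $m=3$
and with expectations restricted to $\Omega$.
\end{corollary}

\section{Scaling of the Knee}\label{sec:knee}

Until Section~\ref{sec:size} we work on the infinite lattice $\Z$ with
deterministic $y$, and $\|y\|_q^q=\sum_j(|r_j|^q+|p_j|^q)$. We fix an even integer
$n\ge2$ and define
\begin{equation}\label{Q}
 Q(y)=\|\nabla^ny\|_2^2+\|y\|_{n+2}^{n+2},\qquad \Lambda(y)=Q(y)^{1/(2n+3)} .
\end{equation}
For a wave of amplitude $\mu^2$ and wavelength $1/\mu$, both parts of $Q$ are of
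size $\mu^{2n+4}$ per site. We shall find a Toda integral comparable to $Q$.

\subsection{Positivity of the Toda integrals}

Let $y$ have finite support, put $a_j=e^{r_j}$, and consider the Lax operator
\[
 (L\psi)_j=a_j\psi_{j+1}+a_{j-1}\psi_{j-1}+2p_j\psi_j
\]
on $\ell^2(\Z)$. Let $L_0=S+S^{-1}$, $G(z)=(z-L)^{-1}$, and
\[
 \cA(z)=e^{-\sum_jr_j}\det\big(I-(L-L_0)(z-L_0)^{-1}\big).
\]
We use the following facts from scattering theory \cite[Ch.~10]{Tes}. The
function $\cA$ is the reciprocal of the transmission coefficient. It is rational
in $\zeta$, where $z=\zeta+1/\zeta$ and $|\zeta|<1$. Its zeros off $[-2,2]$ are
simple and are the eigenvalues of $L$. Finally, $|\cA(x\pm i0)|\ge1$ for
$-2<x<2$.

For a real rational function $f$ without real poles, set
\[
 \Phi_f(y)=-\frac1{8\pi i}\oint f(z)\sqrt{z^2-4}\,\log\cA(z)\,dz .
\]
The contour runs counterclockwise around the convex hull of the spectrum and
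encloses no pole of $f$. At infinity $\sqrt{z^2-4}\sim z$ and $\log\cA$ is real.
Collapsing the contour onto the real axis gives
\begin{equation}\label{sumrule}
 \Phi_f=\frac1{4\pi}\int_{-2}^2f(x)\sqrt{4-x^2}\,\log|\cA(x+i0)|\,dx
 +\frac14\int_{|x|>2}f(x)\sqrt{x^2-4}\;\nu(x)\,dx ,
\end{equation}
where $\nu(x)$ counts the eigenvalues above $x$ if $x>2$, and below $x$ if
$x<-2$. Thus $\Phi_f$ is the integral of $f$ against a \emph{nonnegative} measure.

For polynomial $f$, we may instead use the expansion
\[
 \log\cA=-\sum_jr_j-\sum_{k\ge1}\frac{\tr(L^k-L_0^k)}{kz^k}.
\]
It shows that $\Phi_f$ is a finite combination of $\sum_j r_j$ and these traces.
Its derivative along the Toda vector field therefore vanishes \cite{Fla}. In
particular, $\Phi_1=\sum_j[p_j^2/2+(e^{2r_j}-1-2r_j)/4]$ is the Toda energy. We
define
\[
 J=\Phi_{(4-z^2)^n}.
\]
We shall also need the derivatives
\begin{equation}\label{grad}
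 \partial_{p_j}\log\cA=-2G_{jj},\qquad
 \partial_{r_j}\log\cA=-H_j,\qquad H_j:=1+2a_jG_{j,j+1}.
\end{equation}

\begin{lemma}\label{amp}
If $\|y\|_\infty\le1$, then $\|y\|_{n+2}^{n+2}\le CJ(y)$.
\end{lemma}

\begin{proof}
For $0<\lambda\le1$ let
\[
 f_\lambda(z)=\frac{(4-z^2)^{n+2}}{(4-z^2)^{n+2}+\lambda^{n+2}} .
\]
Since $n$ is even, $f_\lambda\ge0$ on the real line. Its $2n+4$ poles $z_l$ are
simple, lie within $\lambda$ of $\pm2$, satisfy
$|\operatorname{Im}z_l|\ge c\lambda$, and have residues $O(\lambda)$. Moving the
contour to infinity gives
\begin{equation}\label{poles}
 \Phi_1-\Phi_{f_\lambda}=\Phi_{1-f_\lambda}=\sum_l\gamma_l\log\cA(z_l),\qquad
 |\gamma_l|\le C\lambda^{3/2},
\end{equation}
with $\gamma_l$ independent of $y$.

Consider any state with $\|y\|_\infty\le h$, where $\lambda\le h\le1$. Then
$\|L-L_0\|\le6h$. If $z_l$ is near $2$ and $x$ is in the spectrum of $L$, then
\[
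 0<2+7h-x\le|z_l-x|+8h\le C(h/\lambda)|z_l-x| .
\]
Hence, as operators,
\[
 |z_l-L|^{-1}\le C\frac h\lambda\,(2+7h-L)^{-1}
 \le C\frac h\lambda\,(2+h-L_0)^{-1}.
\]
The last resolvent has diagonal entries $((2+h)^2-4)^{-1/2}\le h^{-1/2}$. By the
Cauchy--Schwarz inequality, every entry of $G(z_l)$ is $O(h^{1/2}/\lambda)$. The
poles near $-2$ are treated in the same way, using $-L$. By \eqref{grad} and
\eqref{poles}, every partial derivative of $\Phi_1-\Phi_{f_\lambda}$ at such a
state is at most $C\sqrt{\lambda h}$ in modulus.

Now let $y^h$ be obtained by clipping each component of the given $y$ to
$[-h,h]$. Let $\mathcal N(h)$ be the number of components of $y$ with modulus
above $h$. Since $\partial_{p_j}\Phi_1=p_j$ and $\partial_{r_j}\Phi_1=w(r_j)$, there
is a constant $M\ge1$ such that, for almost every $h\in[M\lambda,1]$,
\[
 \frac d{dh}\Phi_{f_\lambda}(y^h)\ge\Big(\frac h3-C\sqrt{\lambda h}\Big)\mathcal N(h)
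 \ge\frac h4\,\mathcal N(h).
\]
By \eqref{sumrule}, $\Phi_{f_\lambda}(y^{M\lambda})\ge0$. Therefore
\[
 \Phi_{f_\lambda}(y)\ge\frac14\int_{M\lambda}^1h\,\mathcal N(h)\,dh .
\]
Multiply by $\lambda^{n-1}$ and integrate over $0<\lambda<1/M$. The right side
becomes a positive constant times $\|y\|_{n+2}^{n+2}$. The left side is at most
$CJ(y)$ by \eqref{sumrule}, because
$\int_0^\infty f_\lambda(x)\lambda^{n-1}d\lambda=C(4-x^2)^n$ for real $x$.
\end{proof}

\subsection{Long-wave form of the Toda integrals}

A \emph{term} of degree $d$ is an expression
\[
 \phi\cdot\prod_{i=1}^dS^{l_i}\nabla^{k_i}y^{(i)},\qquad y^{(i)}\in\{r,p\},
\]
where $\phi$ is a smooth function of finitely many shifts of $y$. Its
\emph{weight} is $\sum_i(k_i+2)$. Let $\cT(d,W)$ consist of the finite sums of
terms with degree at least $d$ and weight at least $W$. The operator $\nabla$
maps $\cT(d,W)$ into $\cT(d,W+1)$. Indeed,
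$\nabla(F_1F_2)=\nabla F_1\,SF_2+F_1\nabla F_2$, and $\nabla\phi$ is a combination
of shifts of $\nabla y$ with smooth coefficients. Each resulting term has exactly
one more difference.

\begin{lemma}\label{form}
The sequences $\partial_pJ-(-\Delta)^np$ and $\partial_rJ-(-\Delta)^nr$ belong to
$\cT(2,2n+2)$. Consequently
\begin{equation}\label{Jform}
 J=\tfrac12\|\nabla^ny\|_2^2+\sum_j\cR_j,\qquad \cR\in\cT(3,2n+4).
\end{equation}
\end{lemma}

\begin{proof}
For polynomial $f$ write $X_f=\partial_p\Phi_f$ and $Y_f=\partial_r\Phi_f$. Put
$w_j=w(r_j)$, so that $a_j^2=1+2w_j$. Expanding \eqref{grad} in powers of $1/z$
shows that $X_f$ and $Y_f$ are polynomials in finitely many shifts of $p$ and
$w$, since a closed path on $\Z$ crosses each bond an even number of times. They
have no constant term, because at $y=0$ the functions $\sqrt{z^2-4}\,G_{jj}=1$ and
$\sqrt{z^2-4}\,H_j=z$ are entire.

Let $\cP(W)$ be the span of the nonconstant monomials in shifted differences of
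$p$ and $w$ with weight at least $W$, the weight being counted as above. For a
polynomial $F$ without constant term, we claim that
\begin{equation}\label{integrate}
 \nabla F\in\cP(W+1)\quad\Longrightarrow\quad F\in\cP(W).
\end{equation}
To see this, take $l$ large and use $S=1+\nabla$ to express everything through
the independent variables $S^{-l}\nabla^kp$ and $S^{-l}\nabla^kw$, $k\ge0$. This
does not lower weights. If the lowest component $F_0$ of $F$ has weight $W_0$,
then the component of $\nabla F$ of weight $W_0+1$ is the formal derivative of
the differential polynomial $F_0$. It is nonzero, so $W_0\ge W$. The same argument
shows that $\nabla$ is injective on these polynomials. It also preserves degrees.

The entries $(j,j)$ and $(j,j\pm1)$ of $(z-L)G=I$, with the symmetry of $G$, give
\begin{align*}
 2(z-2p_j)G_{jj}&=H_j+H_{j-1},\\
 (z-2p_j)(H_j-H_{j-1})&=2a_j^2G_{j+1,j+1}-2a_{j-1}^2G_{j-1,j-1}.
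\end{align*}
Integrating against $f(z)\sqrt{z^2-4}$, we obtain
\begin{align*}
 X_{zf}-(1+S^{-1})Y_f&=2pX_f,\\
 (1-S^{-1})\big[Y_{zf}-(1+S)X_f\big]&=2p\,(1-S^{-1})Y_f+2w\,SX_f-2S^{-1}(wX_f).
\end{align*}
Suppose $X_f,Y_f\in\cP(W)$. The right sides then lie in $\cP(W+2)$ and $\cP(W+3)$,
respectively, and have no linear part. By \eqref{integrate},
\[
 X_{zf}\equiv(1+S^{-1})Y_f,\qquad Y_{zf}\equiv(1+S)X_f
\]
modulo elements of $\cP(W+2)$ without linear part. Apply this twice and use
$(1+S)(1+S^{-1})=4+\Delta$. We find that, modulo such elements, multiplying $f$
by $4-z^2$ applies $-\Delta$ to $(X_f,Y_f)$.

Since $(X_1,Y_1)=(p,w)$, induction shows that $(\partial_pJ,\partial_rJ)$ equals
$(-\Delta)^n(p,w)$ up to elements of $\cP(2n+2)$ without linear part. The first
assertion follows because $\nabla^k(w-r)\in\cT(2,k+4)$. Integrating the gradient
along the segment from $0$ to $y$ gives \eqref{Jform}.
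\end{proof}

To estimate terms, put $q_k=(2n+4)/(k+2)$. The Gagliardo--Nirenberg inequalities
\cite{Nir} give, for $0\le k<n$,
\begin{equation}\label{GN}
 \|\nabla^ky\|_{q_k}\le C\|\nabla^ny\|_2^{k/n}\|y\|_{n+2}^{1-k/n}\le CQ^{1/q_k},
 \qquad \|\nabla^ky\|_\infty\le C\Lambda^{k+2}.
\end{equation}
To transfer them from $\mathbb R$ to $\Z$, apply them to $\sum_jy_jB_{n+1}(x-j)$,
where $B_i$ is the cardinal B-spline of order $i$. The $k$th derivative of this
function is a series in translates of $B_{n+1-k}$ with coefficients $\nabla^ky$.
The $L^q$ norm of such a series is comparable to the $\ell^q$ norm of its
coefficients \cite[Ch.~5]{DL}.

Thus $\|\nabla^ky\|_q\le C\Lambda^{k+2-1/q}$ when $k<n$ and $q_k\le q\le\infty$, and
also when $k=n$ and $q=q_n=2$. Call a term \emph{admissible} if all $k_i\le n$ and
at most two of them equal $n$. If its weight is $W\ge2n+4$, then
$\sum_i1/q_{k_i}\ge1$, so H\"older exponents can be chosen in these ranges. Hence
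\begin{equation}\label{holder}
 \sum_j|\cR_j|\le C\Lambda^{W-2n-4}\,Q\qquad
 \text{if $\cR$ is admissible of weight $W\ge2n+4$ and $\Lambda\le1$.}
\end{equation}

We also have the following reduction rule.
\begin{quote}
(R) If $\cR\in\cT(d,W)$ and $W-2d\le2n$, then $\cR$ can be replaced by a sum of
admissible terms in $\cT(d,W)$ without changing $\sum_j\cR_j$.
\end{quote}
Indeed, in a term with more than $2n$ differences, expand the surplus ones as
$S-1$. The weight stays at least $W$. If one factor still has $k_i>n$, move
$k_i-n$ differences off it by summation by parts. The other factors then carry
at most $n$ differences in total.

\begin{proposition}\label{coercive}
If $y\in\ell^1$ and $\Lambda(y)$ is sufficiently small, then $cQ\le J\le CQ$.
\end{proposition}

\begin{proof}
Formula \eqref{Jform} extends $J$ smoothly to $\ell^1$, so we may assume finite
support. Apply (R) to \eqref{Jform}. The upper bound follows from \eqref{holder}.
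Terms of weight above $2n+4$ contribute $O(\Lambda Q)$. A term of weight $2n+4$
has at least three factors, so one of them has $k_i<n$. H\"older's inequality with
exponents $q_{k_i}$ and \eqref{GN} bound its sum by
$CQ^{1-\vartheta}\|y\|_{n+2}^{(n+2)\vartheta}$, where $\vartheta=1/(n(n+2))$. By
Lemma~\ref{amp},
\[
 Q\le CJ+C\Lambda Q+CQ^{1-\vartheta}J^\vartheta .
\]
Young's inequality completes the proof.
\end{proof}

\subsection{Effect of the nonintegrable force}

\begin{proposition}\label{life}
Put $s=2m-1$. Let $y(t)$ solve \eqref{fpu} on $\Z$, with $y(0)$ finitely supported
and $\Lambda(y(0))$ sufficiently small. Then
\[
 Q(y(t))\le CQ(y(0))\qquad\text{for }0\le t\le c\,\Lambda(y(0))^{-s}.
\]
\end{proposition}

\begin{proof}
The energy bounds $\|y\|_\infty$, so the solution exists in $\ell^1$ for all time.
Write $V'(r)-w(r)=\gamma r^m+r^{m+1}\phi(r)$ with $\phi$ smooth. Since $J$ is a Toda
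integral,
\[
 \dot J=-\sum_j(\nabla\partial_pJ)\,\big(V'(r)-w(r)\big).
\]
Insert Lemma~\ref{form}. Every contribution except
$\gamma r^m\nabla(-\Delta)^np$ lies in $\cT(m+2,2n+4+s)$, and (R) applies to this
class. Therefore, while $\Lambda\le1$,
\[
 \dot J=-\gamma\sum_j\nabla^{n+1}p\;\nabla^n(r^m)+O(\Lambda^sQ).
\]

By the Leibniz rule, $\nabla^n(r^m)=mr^{m-1}\nabla^nr+\cR$. Here $\cR$ is a sum of
monomials of degree $m$, each with at least $n$ differences spread over at least
two factors. In $\sum_j\cR\,\nabla^{n+1}p$, move one difference from $p$ to $\cR$.
Then expand surplus differences, so that exactly $n+1$ remain on the factors $r$,
still spread over at least two of them. The resulting terms are admissible of
weight $2n+4+s$. Thus
\[
 \dot J=-m\gamma\sum_jr^{m-1}\,\nabla^nr\;\nabla^{n+1}p+O(\Lambda^sQ).
\]

Since $\nabla^{n+1}p=\nabla^n\dot r$, the remaining sum is removed by the usual
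quasilinear correction of the energy,
\[
 \tilde J=J+\frac{m\gamma}2\sum_jr^{m-1}(\nabla^nr)^2 .
\]
Differentiating the correction also produces $r^{m-2}\,\nabla p\,(\nabla^nr)^2$,
which is admissible of weight $2n+4+s$. The correction itself is
$O(\Lambda^{2m-2}Q)$. So, while $\Lambda$ is small, $\tilde J$ is comparable to $Q$
and $|d\tilde J/dt|\le C\Lambda^s\tilde J$. A continuity argument gives the claim.
\end{proof}

\subsection{Effect of lattice size}\label{sec:size}

We return to the random periodic chain, viewed as a periodic sequence on $\Z$.
We apply Proposition~\ref{life} to a piece whose length is a fixed power of
$1/\mu$. This costs little, because the length enters $\Lambda$ only through its
$(2n+3)$th root. The rest of the chain is excluded by a propagation estimate of
the kind used in \cite{MPPT}.

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\ell=\lceil\mu^{-2s}\rceil$, so that $T_*=\mu^{-s+2\delta}\le\ell^{1/2}$. Given
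$k$ and $q$, choose an even $n>k$ so large that $q_k\ge q$ and
$\ell^{2s/(2n+3)}\le\mu^{-\delta}$. The data are sums of independent centered
sub-Gaussian variables, so for all $i\ge0$ and $b\ge2$,
\begin{equation}\label{subg}
 \big(\E|\nabla^iy_j(0)|^b\big)^{1/b}\le C_i\sqrt b\,\mu^{i+2}.
\end{equation}

\emph{Step 1: a crude bound.} Let
\[
 Z=1+\sup_{i\ge0}\frac1{2i+1}\sum_{|j|\le i}e_j(0).
\]
By the maximal ergodic inequality and \eqref{subg},
$(\E|Z-1|^b)^{1/b}\le Cb^2\eps^2$ for $b\ge2$. Hence $Z$ has bounded moments of
each order, and taking $b=c/\eps$ gives $\mathbb P(Z>2)\le e^{-c/\eps}$.

Put $\omega_j=(1+|j|/(\ell Z))^{-4}$ and $\mathcal E=1+\sum_j\omega_je_j$. Then
$\mathcal E(0)\le C\ell Z^2$ and $|\nabla\omega_j|\le C\omega_j^{5/4}/(\ell Z)$. We
have $\dot e_j=p_{j+1}V'(r_j)-p_jV'(r_{j-1})$, and by \eqref{V},
\[
 |p_{j+1}V'(r_j)|\le C(e_j+e_{j+1})+C(e_j+e_{j+1})^{5/4}.
\]
Summation by parts gives $\dot{\mathcal E}\le C\mathcal E^{5/4}/(\ell Z)$. Since
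$T_*\mathcal E(0)^{1/4}/(\ell Z)\le C\ell^{-1/4}$ is small, $\mathcal E$ at most
doubles by time $T_*$. Thus, for every realization,
\begin{equation}\label{crude}
 e_j(t)\le C\ell Z^2\qquad(|j|\le\ell,\ 0\le t\le T_*).
\end{equation}

\emph{Step 2: a finite piece.} Let $\chi$ be smooth, equal to $1$ on $[-1,1]$, and
supported in $[-2,2]$. Let $\tilde y(t)$ solve \eqref{fpu} on $\Z$ with
$\tilde y_j(0)=\chi(j/\ell)y_j(0)$. By \eqref{subg} and $1/\ell\le\mu$,
\begin{equation}\label{Q0}
 \big(\E\,Q(\tilde y(0))^b\big)^{1/b}\le Cb^{(n+2)/2}\,\ell\mu^{2n+4}\qquad(b\ge2).
\end{equation}
Markov's inequality with $b=c\ell^{2/(n+2)}$ shows that the event
\[
 \Omega_0=\{Z\le2,\ Q(\tilde y(0))\le\ell^2\mu^{2n+4}\}
\]
satisfies $\mathbb P(\Omega_0^c)\le\exp(-2\eps^{-\eta})$ for some $\eta>0$. On
$\Omega_0$ we have $\Lambda(\tilde y(0))^s\le\mu^{s-\delta}$, so
Proposition~\ref{life} gives
\begin{equation}\label{Qt}
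 Q(\tilde y(t))\le CQ(\tilde y(0))\qquad(0\le t\le T_*).
\end{equation}
In particular $\|\tilde y(t)\|_\infty\le1/2$.

\emph{Step 3: comparison.} Work on $\Omega_0$, and let
$d_i(t)=\max_{|j|\le i}|r_j-\tilde r_j|$. By \eqref{crude} and \eqref{V}, for
$|j|\le\ell$ we have $|r_j|\le C\ell^{1/4}$, and $|V''|\le C\ell^{1/2}$ between $r_j$
and $\tilde r_j$. The equation $\ddot r=\Delta V'(r)$ gives
\[
 d_i(t)\le C\ell^{1/2}\int_0^t(t-t')\,d_{i+1}(t')\,dt'\qquad(i<\ell).
\]
Iterating $I=\lfloor\ell/4\rfloor$ times, we get for $i\le3\ell/4$ and $t\le T_*$
\[
 d_i(t)\le C\ell^{1/4}\,\frac{(C\ell^{1/2}T_*^2)^I}{(2I)!}
 \le C\ell^{1/4}(C\ell^{-1/2})^I .
\]
After integrating the equation for $p$, this yields
$|y_j(t)-\tilde y_j(t)|\le e^{-\ell}$ for $|j|\le\ell/2$ and $t\le T_*$.

\emph{Step 4: averaging.} By shift invariance, $\E|\nabla^ky_j(t)|^{q_k}$ equals
its own average over $|j|\le\ell/4$. On $\Omega_0$ use Step~3, \eqref{GN}, and
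\eqref{Qt}. On its complement use \eqref{crude}. With \eqref{Q0} this gives
\[
 \E|\nabla^ky_j(t)|^{q_k}\le\frac C\ell\,\E\,Q(\tilde y(0))+Ce^{-\ell}
 +C\,\E\big[\mathbf 1_{\Omega_0^c}(\ell Z^2)^{q_k/2}\big]\le C\mu^{2n+4}.
\]
Since $2n+4=(k+2)q_k$, this proves \eqref{moments}.

The first bound in \eqref{tail} follows from Parseval's identity and
$|e^{i\theta}-1|\ge2|\theta|/\pi$ for $|\theta|\le\pi$. The second follows from
energy conservation and $|V(r)-r^2/2|\le C(|r|^3+r^4)$. For the third, Gibbs'
inequality with the weights $e^{-|\theta_l|/\mu}$ gives
\[
 \log n_{\rm eff}\le\log\sum_le^{-|\theta_l|/\mu}
 +\frac{\sum_l|\theta_l|E_l}{\mu\sum_lE_l}\le\log(CN\mu),
\]
where we used $N\mu\ge2\pi/A$.
\end{proof}

\section{Scaling of the Transfer Time}\label{sec:time}

We now prove Theorem~\ref{thm2}. Throughout, $0\le t\le\bar T$, so that
\eqref{moments} holds and $\mu^5t\le\eps^\delta$.

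Part (a) is short. The linear part of \eqref{fpu} conserves each $E_k$, so
\[
 \Big|\frac d{dt}\sum_{|k|\le K}E_k\Big|
 \le\frac{\kappa}{\eps^2}\,\big(\E p_j^2\big)^{1/2}
 \big(\E|V'(r_j)-r_j|^2\big)^{1/2}\le C\eps\kappa .
\]
Together with $\sum_kE_k=1+O(\eps)$, this gives (a).

\subsection{Approximate conservation laws}

Let $B$ be an even Schwartz function whose Fourier transform $\hat B$ takes
values in $[0,1]$, equals $1$ on $[-2,2]$, and has compact support in
$(-\pi,\pi)$. Put $\mathcal If(x)=\sum_jf_jB(x-j-\frac12)$ and
\[
 R=\eps^{-1}\mathcal Ir,\qquad P=\eps^{-1}\sum_jp_jB(x-j),\qquad
 u=\frac{R+P}2,\qquad v=\frac{R-P}2 .
\]
These functions have period $N$. At $t=0$ we have $u=u_0$ and $v=v_0$. At all
times the Fourier coefficients of $u$ satisfy $\E|\hat u_k|^2\le E_k$ for
$|k|<N/2$, and vanish otherwise.

In this section $\av F=\E\,N^{-1}\int_0^NF\,dx$ and $\|F\|_q=\av{|F|^q}^{1/q}$. For a
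function, $O(\mu^i)$ denotes a bound in $\|\cdot\|_q$ for every $q<\infty$. The
derivative $\partial_x^k\mathcal If$ is obtained from $\nabla^kf$ by summation
against a Schwartz kernel, with Fourier transform
$\hat B(\theta)\,(i\theta/(e^{i\theta}-1))^k$. So \eqref{moments} gives
$\partial_x^ku,\ \partial_x^kv=O(\mu^k)$.

With $\partial_*F(x)=F(x+\frac12)-F(x-\frac12)$, the equations \eqref{fpu} become
\[
 R_t=\partial_*P,\qquad
 P_t=\partial_*R+\eps^{-1}\partial_*\mathcal I(r^2)
 +\eps^{-1}\partial_*\mathcal I\big(V'(r)-r-r^2\big).
\]
The last term is $O(\mu^5)$, because $|V''(r)-1-2r|\le Cr^2$. By Taylor's formula,
we may replace $\partial_*$ by $\partial_x+\partial_x^3/24$ in the linear terms and
by $\partial_x$ in the quadratic term, with errors $O(\mu^5)$.

Next split $r=r'+r''$, where $r'$ is obtained with the Fourier multiplier
$\hat B(4\theta)$. Then $\mathcal I(r'^2)=(\mathcal Ir')^2$ exactly. For every $k$,
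the sequence $r''$ is the convolution of $\nabla^kr$ with a summable kernel. Hence
$\partial_x[\mathcal I(r^2)-(\mathcal Ir)^2]=O(\mu^k)$ for every $k$. Writing
$D=\partial_t-\partial_x$, we conclude that
\begin{equation}\label{uv}
 Du=\tfrac1{24}u_{xxx}+\tfrac\eps2\big((u+v)^2\big)_x+O(\mu^5),\qquad
 Du=O(\mu^3),\qquad Dv=-2v_x+O(\mu^3).
\end{equation}

Define three densities and three fluxes:
\begin{align*}
 \rho_0&=1-\tfrac\eps2v, & F_0&=v,\\
 \rho_1&=u+\tfrac\eps4v^2, & F_1&=\tfrac12u^2+uv+\frac{u_{xx}}{24\eps},\\
 \rho_2&=u^2+\tfrac\eps2(u^2v+uv^2), &
 F_2&=\tfrac23u^3+u^2v+\frac{2uu_{xx}-u_x^2}{24\eps}.
\end{align*}
All six are $O(1)$. By \eqref{uv}, applying $D$ to the $O(\eps)$ corrections in
$\rho_0,\rho_1,\rho_2$ gives, up to $O(\mu^5)$, the expressions $\eps v_x$,
$-\eps vv_x$, and $-\eps(u^2v_x+2uvv_x)$. Adding $0$, $Du$, and $2uDu$, respectively,
we find
\begin{equation}\label{cons}
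 D\rho_i=\eps\,\partial_xF_i+O(\mu^5),\qquad i=0,1,2 .
\end{equation}
In particular $\av{u^2}=\frac12+O(\eps^\delta)$.

\subsection{Arrival of energy at the knee}

\begin{proof}[Proof of Theorem~\ref{thm2}(b)]
We shall bound from below the time average of
\[
 \Gamma(t)=\mu^{-1}\|u_x\|_2+\mu^{-2}\|u_{xx}\|_2 .
\]
Let $\sigma\in(0,1)$; constants are independent of $\sigma$ until it is chosen.
Split $u_0=u_<+u_>$, where $u_<$ contains the modes with $|k|\le\sigma K$. Then
$\|u_<\|_2\le\sqrt\sigma$. Define a periodic function $\varphi$ by
\[
 D\varphi=\eps\,(F_1-\tfrac18),\qquad \varphi(0)=\partial_x^{-1}u_>,
\]
using the antiderivative of mean zero. By \eqref{cons},
$D(\varphi_x-\rho_1)=O(\mu^5)$. Hence
\begin{equation}\label{phi}
 \|\varphi_x-u\|_2\le\sqrt\sigma+C\eps^\delta,\qquad
 \|\varphi(t)\|_2\le\frac1{\sigma\kappa}+C\eps t .
\end{equation}

Write $\varphi_\pm=\max(\pm\varphi,0)$. Let $g(\varphi)$ be either $\varphi$ or
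$\varphi_+$. For almost every $t$, \eqref{cons} and an integration by parts give
\begin{equation}\label{gphi}
 \frac d{dt}\av{g(\varphi)\rho_i}
 =\eps\av{g'(\varphi)\big[(F_1-\tfrac18)\rho_i-\varphi_xF_i\big]}
 +O(\mu^5\|\varphi\|_2).
\end{equation}
In the square bracket, first replace $\varphi_x$ by $u$, then replace $\rho_i$ by
$u^i$, and finally drop the terms containing $u_x$ or $u_{xx}$. By \eqref{phi} and
the Cauchy--Schwarz inequality, the total error in $\|\cdot\|_1$ is at most
$C(\sqrt\sigma+\eps^\delta+\Gamma)$. The terms containing $v$ cancel, and what
remains is
\[
 \tfrac12u^2-\tfrac18\quad(i=0),\qquad\qquad
 -\tfrac16u^4-\tfrac18u^2\quad(i=2).
\]

Now consider
\[
 \mathcal M=\av{\varphi_+\rho_2+\tfrac14\varphi_-\rho_0}
 =\av{\varphi_+(\rho_2+\tfrac14\rho_0)}-\tfrac14\av{\varphi\rho_0}.
\]
The first expression shows that
$-C\eps\|\varphi\|_2\le\mathcal M\le C\|\varphi\|_2$. We differentiate the second.
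The bracket belonging to $\rho_2+\frac14\rho_0$ reduces to
$-\frac16u^4-\frac1{32}\le0$. The other part contributes
$-\frac14\av{\frac12u^2-\frac18}=-\frac1{32}+O(\eps^\delta)$. Therefore
\[
 \dot{\mathcal M}\le-\frac\eps{32}+C\eps\,(\sqrt\sigma+\eps^\delta+\Gamma)
 +C\mu^5\|\varphi\|_2 .
\]
Integrate over $[0,t]$, use \eqref{phi}, and divide by $\eps t$. This gives
\[
 \frac1{32}\le\frac Ct\int_0^t\Gamma\,dt'+C\sqrt\sigma+C\eps^\delta
 +\frac{C\tau}{\sigma t}.
\]
Choose $\sigma$ small and then $C_1$ large. For $t\ge C_1\tau$, the time average of
$\Gamma$, and hence that of $\Gamma^2$, is at least a positive constant.

With $x_k=|\theta_k|/\mu$ we have $\Gamma^2\le2\sum_k(x_k^2+x_k^4)E_k$. By
\eqref{tail} with $n=0$ and $n=3$, the modes with $x_k<c_1$ or $x_k>1/c_1$
contribute at most $Cc_1^2$. On the other modes $x_k^2+x_k^4\le2c_1^{-4}$. Taking
$c_1$ small proves (b).
\end{proof}

\subsection{Effect of initial bandwidth}

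\begin{proof}[Proof of Theorem~\ref{thm2}(c)]
The lower bound on $T_3$ follows from (a). If $\kappa<c_1\mu$, the modes in (b)
lie outside the initial band, so $T_3\le C_1\tau$ whenever $c_0\le c_2$.

Suppose then that $c_1\mu\le\kappa\le A\mu$. Let $\Pi$ project onto the modes
$|k|>K$, and put $\psi=\partial_x\Pi(u_0^2)$. Its frequencies are at most $2\kappa$,
so $\|\partial_x^i\psi\|_2\le C\mu^{i+1}$. For $k>K$, the $k$th Fourier coefficient
of $u_0^2$ is $(4K)^{-1}\sum_{k_1+k_2=k}\xi_{k_1}\xi_{k_2}$. The products belonging
to different unordered pairs are orthogonal, and each has second moment at least
$1$. There are $K(K+1)/2$ ordered pairs with $k_1+k_2>K$. Counting both signs of
$k$, we get $\|\Pi(u_0^2)\|_2^2\ge1/16$, and so $\|\psi\|_2\ge c_1\mu/4$.

Let $\Psi(t)=\av{u(x,t)\psi(x+t)}$, so that $\Psi(0)=0$. By \eqref{uv},
\[
 \dot\Psi=-\tfrac1{24}\av{u\,\psi'''(x+t)}
 -\tfrac\eps2\av{(u+v)^2\psi'(x+t)}+O(\mu^6).
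\]
Also by \eqref{uv}, $u=u_0(x+t)+O(\mu^3t)$ and $v=v_0(x-t)+O(\mu^3t)$. Inserting
these approximations costs $O(\mu^7t)$. The first average then vanishes, because
$u_0$ and $\psi$ share no modes. The terms containing $v_0$ vanish as well, since
$v_0$ is independent of $u_0$, $\E v_0=0$, and $\E v_0^2$ is constant. Thus
\[
 \dot\Psi=\tfrac\eps2\|\psi\|_2^2+O(\mu^6+\mu^7t)
 \ge\mu^4\Big(\frac{c_1^2}{32}-C\mu^2-C\mu^3t\Big).
\]
At $t=c\mu^{-3}$, with $c$ small, we have $\Psi\ge c'\mu$. Since
$\Psi\le C\mu\|\Pi u\|_2$, the sum $\sum_{|k|>K}E_k\ge\|\Pi u\|_2^2$ is then at
least a positive constant. Finally, $\mu^{-3}\le A\tau$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Modify $V$ outside $[-1,1]$ so that \eqref{V} holds with $m=3$. Take the event
$\Omega_0$ of Section~\ref{sec:size} for one fixed choice of $n$. By Steps~2
and~3, the modified chain has $|r_0(t)|<1$ on $\Omega_0$ for all $t\le\bar T$. Let
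$\Omega$ be the intersection of the $N$ translates of $\Omega_0$. On $\Omega$ the
two chains coincide up to time $\bar T$, and
$\mathbb P(\Omega^c)\le N\exp(-2\eps^{-\eta})\le\exp(-\eps^{-\eta})$.

Restricting expectations to $\Omega$ preserves the upper bounds on moments. By
\eqref{moments} with $q=4$, it lowers the $E_k$ by at most
$C\,\mathbb P(\Omega^c)^{1/2}$ in total. All the remaining statements follow after
adjusting the constants.
\end{proof}

\section{Conclusion}

The exponents predicted in \cite{BKL} for the position of the knee and for the
transfer time follow from the equations of motion, uniformly in the size of the
lattice. Over the range of bandwidths in Theorem~\ref{thm2}, the scale of the
knee does not depend on the initial band, while the transfer time is inversely
proportional to its width. For $K\sim N\sqrt\eps$, the knee outlives its
formation time by at least a factor of order $\eps^{-1+\delta}$.

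Some features of the simulations remain unproved. We measure transfer by energy
fractions, whereas \cite{BKL} uses spectral entropy. We have not shown that the
spectrum below the knee is flat, and we bound $n_{\rm eff}$ only from above. Our
tail estimate is not exponential. Nor do we claim that the lifetime is optimal:
the simulations of \cite{BP11} suggest that equipartition in the generic chain
takes a time of order $\eps^{-9/2}$.

\end{document}
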